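\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}

\begin{document}

\title{Spectrally Stable Excited States for NLS\\ with Power Nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}. Excited states of the focusing pure power nonlinear Schr\"odinger equation are generally expected to be unstable. We prove that in every sufficiently large dimension $n$, and for every power $1<p\le 1+4/(n+6)$, there are excited states whose linearized operators have purely imaginary spectrum. No symmetry is imposed on the perturbations. These states are vortices which vanish on a complex quadric cone. Their number and their Morse indices tend to infinity with $n$.

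\section{Introduction}

We study the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\pd_t\psi=-\Delta\psi-|\psi|^{p-1}\psi,\qquad x\in\R^n,
\end{equation}
and its solitary waves $\psi=Q(x)e^{it}$, where $0\ne Q\in H^1(\R^n;\C)$ solves
\begin{equation}\label{Qeq}
-\Delta Q+Q=|Q|^{p-1}Q .
\end{equation}
For $H^1$-subcritical $p$ there is one positive solution up to translation, the {\it ground state}. Solutions which are not obtained from it by a translation and a change of phase are {\it excited states}. There are infinitely many when $n\ge2$.

Put $\psi=(Q+h)e^{it}$ and linearize in the pair $(h,\bar h)$. The resulting {\it linearized operator} on $L^2(\R^n;\C^2)$ is $\cL=-i\sigma_3\cA$, where $\sigma_3=\mathrm{diag}(1,-1)$ and
\begin{equation}\label{Adef}
\cA=-\Delta+1-|Q|^{p-1}-\frac{p-1}2|Q|^{p-1}
\begin{bmatrix}1&Q/\bar Q\\ \bar Q/Q&1\end{bmatrix}
\end{equation}
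is the Hessian of the action. We call $Q$ {\it spectrally stable} if the spectrum of $\cL$ lies on the imaginary axis. The ground state is spectrally stable exactly when $p\le p_c:=1+4/n$; see \cite{W,CGNT}. The proof rests on the fact that $\cA$ has only one negative eigenvalue.

This argument is not available for excited states, and the usual expectation is that they are unstable; see \cite{S} for real solutions and \cite[\S4]{CGNT} for vortices. Growing modes have been found in various cases by Grillakis \cite{Gri}, Jones \cite{J} and Mizumachi \cite{M}. On the other hand, Chang, Gustafson, Nakanishi and Tsai \cite{CGNT} computed the spectra of two planar vortices and saw no growing mode for $p$ very close to $1$. They warned that this might be a numerical artifact, and asked for an analytic verification. To our knowledge, the underlying question has remained open in every dimension:
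\begin{quote}
{\it Can an excited state of \eqref{nls} be spectrally stable?}
\end{quote}
The goal of this paper is to show that it can. Our results are as follows.

\begin{enumerate}
\item {\bf Stable excited states.} Write $\R^n=\C^k\times\R^l$, and consider the solutions of least action with the same symmetry as the polynomial $z_1^2+\dots+z_k^2$. For fixed $l\ge 0$ and large $k$, they are spectrally stable whenever
\begin{equation}\label{range}
1<p\le1+\frac4{n+6}
\end{equation}
(Theorem \ref{main}). This covers all but a fraction $6/(n+6)$ of the interval of powers on which the ground state is stable. By varying $l$ we get as many inequivalent stable excited states as we wish, in every large dimension (Corollary \ref{many}).

\item {\bf Stability far from a minimum.} For these solutions $\cA$ has at least $4k$ negative eigenvalues. Nevertheless the linearized flow grows at most polynomially, and a perturbation of size $\delta$ stays small under \eqref{nls} for a time $\delta^{-c}$ (Corollary \ref{dyn}).

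\item {\bf The limit of large dimension.} After rescaling, the solutions converge along subsequences to a Gaussian times a planar vortex $F$ solving
\[
2(-\Delta+\xi\cdot\nabla)F=(\log|F|+\mu)F,\qquad \xi\in\R^2
\]
(Proposition \ref{conv}). The factor $2$ is the degree of the polynomial, and it is the source of the stability. It spaces the linear frequencies widely enough that modes of positive and negative energy with the same symmetry do not meet. We prove this by hand; no numerical computation is used.
\end{enumerate}

Several questions are {\it not} answered here.
\begin{enumerate}
\item The proof is by compactness and gives no explicit dimension. In particular it says nothing about the planar vortices of \cite{CGNT}.
\item Our solutions are complex-valued. We do not treat real sign-changing solutions.
\item We do not claim orbital stability for all time. The radiation mechanism of \cite{CM} suggests a slow, purely nonlinear instability.
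\end{enumerate}

We close with some related work. Spectrally stable vortices have been found numerically for the cubic-quintic equation \cite{PW} and for trapped condensates \cite{KP}. Small spectrally stable excited states exist in the presence of a suitable potential; see the discussion in \cite{CM}. The role of modes of negative energy (negative Krein signature) is explained in \cite{CPV,LZ}. Constructing solutions by minimization in a symmetry class is standard \cite{L2,BW,CS,MT}. The logarithmic equation is known to describe the limit $p\to1$ in a fixed dimension \cite{WZ,CCFP}, and the passage from large spheres to Gauss space is classical \cite{B}. Our a priori estimate combines a one-dimensional bound with the Sobolev inequality on a sphere, in the spirit of \cite{DEL}. The use of the derivatives of a vortex as positive comparison functions comes from Ginzburg--Landau theory \cite{OS,GS}.

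The paper is organized as follows. In Section \ref{s2} we construct the solutions, state the theorem, and split $\cL$ according to symmetry. In Section \ref{s3} we pass to the limit $k\to\infty$. In Section \ref{s4} we study the limiting vortex. In Section \ref{s5} we return to $\cL$.

{\it Notation}: $(f,g)$ is the $L^2$ inner product for the measure under discussion. For a Hermitian form we write $\fa(X)=\fa(X,X)$. The constants $c,C>0$ may depend on $l$. Except in Section \ref{sdyn}, they do not depend on $k$ or $p$.

\section{Vortices on a complex quadric}\label{s2}

\subsection{Existence and the main theorem}

Let $n=2k+l$ with $k\ge5$, and let $1<p<1+4/(n-2)$. Write $x=(z,x')\in\C^k\times\R^l$ and
\[
z\cdot z=z_1^2+\dots+z_k^2=|z\cdot z|\,e^{i\theta}.
\]
Let $G=O(k)\times U(1)$, and let $H^1_G$ be the space of $u\in H^1(\R^n)$ such that
\[
u(e^{i\alpha}Rz,x')=e^{2i\alpha}u(z,x')\qquad(\alpha\in\R,\ R\in O(k)).
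\]
The $O(k)$-orbit of $z$ is determined by $|z|$ and $z\cdot z$. Hence each such $u$ has the form $\phi(|z|,|z\cdot z|,x')e^{i\theta}$, and $|\nabla u|^2=|\nabla\phi|^2+|\nabla\theta|^2|\phi|^2$.

\begin{lemma}
The quotient $\|u\|_{H^1}^2/\|u\|_{L^{p+1}}^2$ has a minimizer $Q=\phi e^{i\theta}$ in $H^1_G$ which solves \eqref{Qeq}, with $\phi\ge0$ radial and nonincreasing in $x'$. It vanishes exactly where $z\cdot z=0$.
\end{lemma}

\begin{proof}
Replacing $\phi$ by the symmetric decreasing rearrangement of $|\phi|$ in $x'$ does not increase the quotient. For a bounded sequence of rearranged functions, the mass in a unit ball tends to zero uniformly as its center goes to infinity, because there are more and more disjoint unit balls with at least the same mass. Such a sequence is therefore precompact in $L^{p+1}$, as in \cite{L1}, and a minimizer exists. By symmetric criticality a positive multiple of it solves \eqref{Qeq}. The strong maximum principle gives $\phi>0$ off the cone.
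\end{proof}

We call any such minimizer a {\it quadric vortex}; uniqueness will not be needed. By standard elliptic estimates, $Q$ is $C^2$ and decays exponentially together with its first two derivatives.

\begin{theorem}\label{main}
For each integer $l\ge0$ there is $k_0$ with the following property. Let $k\ge k_0$, $n=2k+l$ and $1<p\le1+4/(n+6)$, and let $Q$ be a quadric vortex. Then

(a) the spectrum of $\cL$ on $L^2(\R^n;\C^2)$ is purely imaginary;

(b) $\cA$ has at least $4k$ negative eigenvalues.
\end{theorem}

The zero set of $Q$ is invariant under exactly an $l$-dimensional space of translations. So different values of $l$ give solutions which are not related by a symmetry, and we obtain:

\begin{corollary}\label{many}
For each $N$ there is $n_0$ such that, for all $n\ge n_0$ and all $p$ satisfying \eqref{range}, equation \eqref{nls} has at least $N$ inequivalent spectrally stable excited states.
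\end{corollary}

\subsection{Coordinates on the sphere}

Let $V=O(k)/O(k-2)$ be the set of $\nu=\nu_1+i\nu_2$ with $\nu_1,\nu_2\in\R^k$ orthonormal. Almost every $z$ can be written uniquely as
\[
z=\frac r{\sqrt2}\big(\cos t\;\nu+\sin t\;e^{i\theta}\bar\nu\big),\qquad 0<t<\pi/4,
\]
and then $|z|=r$ and $z\cdot z=r^2\sin2t\,e^{i\theta}$. Split $d\nu=i\nu\,d\chi+d\nu_\perp$, with $d\nu_\perp$ orthogonal to $\nu_1$ and $\nu_2$. The metric of the unit sphere $S=S^{2k-1}$ is
\[
dt^2+\cos^2t\,d\chi^2+\sin^2t\,(d\theta-d\chi)^2+\tfrac12|\cos t\,d\nu_\perp+\sin t\,e^{i\theta}d\bar\nu_\perp|^2 .
\]
Therefore
\begin{equation}\label{grad}
|\nabla_Sw|^2=|\pd_tw|^2+\frac{|\pd_\theta w|^2}{\sin^2t}+\frac{|(\pd_\chi+\pd_\theta)w|^2}{\cos^2t}+2|\nabla_\perp w|_t^2,
\end{equation}
where the form $|\nabla_\perp w|_t^2$ lies between $(1\pm\sin2t)^{-1}|\nabla_\perp w|^2$. Set
\[
\xi=\rho e^{i\theta}\in\R^2,\qquad \rho=\sqrt k\sin2t .
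\]
The normalized measure $dS$ is the product of the invariant probability measure on $V$ and $d\gamma_k=c_k(1-\rho^2/k)^{(k-3)/2}d\xi$. As $k\to\infty$, $\gamma_k$ tends to the Gaussian measure $d\gamma=(2\pi)^{-1}e^{-\rho^2/2}d\xi$.

We need two inequalities for real functions $\varphi(\rho)$. The variable $\xi/\sqrt k$ is distributed like the first two coordinates on $S^k$, and under this identification $|\nabla_S\varphi|^2=4|\nabla_{S^k}\varphi|^2$. The sharp Sobolev inequality on $S^k$ (see \cite{B}) thus reads
\begin{equation}\label{sob}
\|\varphi\|^2_{L^{2k/(k-2)}(S)}\le\int_S\varphi^2+\frac1{k(k-2)}\int_S|\nabla_S\varphi|^2 .
\end{equation}
Also, integration by parts gives $\frac{k-1}k\int\rho^2\varphi^2d\gamma_k=2\int(1-\rho^2/k)(\varphi^2+\rho\varphi\varphi')d\gamma_k$, and so
\begin{equation}\label{hardy}
\int_S\rho^2\varphi^2\le C\int_S\big(\varphi^2+k^{-1}|\nabla_S\varphi|^2\big).
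\end{equation}

We recall the harmonic analysis of $V$ \cite{Ge}. The representations of $O(k)$ in $L^2(V)$ are those with highest weight $\pi=(j_1,j_2)$, $j_1\ge j_2\ge0$. Each is real and occurs $j_1-j_2+1$ times. The copies are labelled by the eigenvalue $c$ of $-i\pd_\chi$, which runs from $j_2-j_1$ to $j_1-j_2$ in steps of $2$. Subtracting $c^2$ from the Casimir eigenvalue, we have on such a copy
\begin{equation}\label{cas}
-\Delta_\perp=j_1(j_1+k-2)+j_2(j_2+k-4)-c^2\ \ge\ (k-4)j,\qquad j:=j_1+j_2 .
\end{equation}

\subsection{Symmetry sectors}

Say that $X=(h_1,h_2)$ has {\it charge} $q$ if the rotation $z\mapsto e^{i\alpha}z$ multiplies $h_1$ by $e^{i(q+2)\alpha}$ and $h_2$ by $e^{i(q-2)\alpha}$. Fix a nonzero real vector in each $\pi$. The {\it sector} $(\pi,q)$ consists of the functions of charge $q$ which are images of this vector under $O(k)$-equivariant linear maps. Both $\cA$ and $\sigma_3$ preserve the sectors. An element of the sector $(\pi,q)$ has the form
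\begin{equation}\label{sector}
X=\sum_{c}e_c(\nu)\begin{bmatrix}u_c\,e^{i(m+1)\theta}\\ w_c\,e^{i(m-1)\theta}\end{bmatrix},\qquad q=c+2m,
\end{equation}
where the $e_c$ are orthonormal in $L^2(V)$ and $u_c,w_c$ depend on $(r,\rho,x')$. In particular $q\equiv j$ modulo $2$.

\begin{lemma}\label{red}
Suppose $p<p_c$ and $Q$ is not spectrally stable. Then some sector $(\pi,q)$ with $q\ge0$ and $(j,q)\ne(0,0)$ contains $X\ne0$ with
\begin{equation}\label{eig}
\cA X=\Omega\sigma_3X,\qquad\Omega\notin\R .
\end{equation}
The forms of $\cA$ and $\sigma_3$ both vanish at $X$. If $(\pi,q)$ is $((1,0),1)$ or $((2,0),0)$, they both vanish on a two-dimensional subspace of the sector.
\end{lemma}

\begin{proof}
By Weyl's theorem, the non-real spectrum of $\sigma_3\cA$ consists of eigenvalues. An eigenspace is $G$-invariant, so it meets some sector. The map $(h_1,h_2)\mapsto(\bar h_2,\bar h_1)$ changes $(q,\Omega)$ to $(-q,-\bar\Omega)$, so we may assume $q\ge0$. Since $(X,\cA X)=\Omega(X,\sigma_3X)$ and both forms are real, both vanish.

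Suppose $j=q=0$. Write $X=((\varphi_1+\varphi_2)e^{i\theta},(\varphi_1-\varphi_2)e^{-i\theta})$. Then $L_+\varphi_1=\Omega\varphi_2$ and $L_-\varphi_2=\Omega\varphi_1$, where
\[
L_-=-\Delta+|\nabla\theta|^2+1-\phi^{p-1},\qquad L_+=L_--(p-1)\phi^{p-1}.
\]
We argue as for the ground state \cite{W,CGNT}. Minimality of $Q$ implies that, on $G$-invariant functions, $L_-\ge0$ and $L_+$ has at most one negative eigenvalue. The function $\phi_1=(\frac2{p-1}+x\cdot\nabla)\phi$ satisfies $L_+\phi_1=-2\phi$, and $(\phi_1,L_+\phi_1)<0$ because $p<p_c$. Hence $L_+\ge0$ on $\phi^\perp$. Now $L_-\phi=0$ gives $\varphi_1\perp\phi$, and $(X,\cA X)=0$ gives $(\varphi_1,L_+\varphi_1)+(\varphi_2,L_-\varphi_2)=0$. Thus $L_-\varphi_2=0$, and so $X=0$, a contradiction.

For the last claim it suffices to find $Y\ne0$ in the sector with $\cA Y=0$ and $(Y,\sigma_3Y)=0$, since \eqref{eig} then gives $(Y,\sigma_3X)=0$. In the first sector, let $e\in\R^k$ be the fixed vector and take $Y=e\cdot\pd_{\bar z}(Q,\bar Q)$. Its two components have equal norms, by Plancherel's theorem.

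In the second sector the fixed vector is a real symmetric traceless matrix $\Sigma$. Take $Y=(h,\bar h)$ with $h=\frac d{dt}Q(e^{it\Sigma}z,x')|_{t=0}$. If $h$ were zero, it would be zero for all such $\Sigma$, by irreducibility. Then $Q$ would be invariant under $SU(k)$, hence radial in $z$. This contradicts $Q(iz,x')=-Q(z,x')$.
\end{proof}

\section{The limit of large dimension}\label{s3}

From now on $l$ is fixed, and we consider a sequence of quadric vortices with $k\to\infty$ and $p=p_k$ satisfying \eqref{range}. We pass to subsequences without comment, and often omit the index $k$.

\subsection{Rescaling}

Set
\[
\e=p-1,\qquad a=k-1,\qquad b=2-a\e,\qquad \tau=\frac1\e-\frac{n-2}4 .
\]
Condition \eqref{range} says exactly that $\tau\ge2$. Note that $1/\e=a/2+\tau+l/4$ and $b=2\e(\tau+l/4)$. We may assume $b\to b_\infty\in[0,2]$. Introduce the variables
\[
r=\sqrt{2a\tau}\,e^s,\qquad y=\sqrt a\,s,\qquad x'=\sqrt\tau\,\eta,
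\]
and write a function $u$ on $\R^n$ as a constant times $r^{-a}w$. With integrals taken against $dy\,d\eta\,dS$, define
\begin{gather*}
T(w)=\int\tfrac12|w_y|^2+\tfrac1{2a}|\nabla_Sw|^2,\qquad
\|w\|^2=\int e^{2s}|w|^2,\qquad P(w)=\int e^{bs}|w|^{2+\e},\\
E(w)=T(w)+\frac a2\int|w|^2+\|\nabla_\eta w\|^2+\tau\|w\|^2 .
\end{gather*}
Then $E(w)$ and $\tau\|w\|^2$ are the same multiple of $\|u\|_{H^1}^2$ and $\|u\|_{L^2}^2$, and $P(w)$ is a multiple of $\|u\|^{p+1}_{L^{p+1}}$. For a suitable choice of the constant, \eqref{Qeq} becomes
\begin{equation}\label{veq}
-\tfrac12v_{yy}-\tfrac1{2a}\Delta_Sv-e^{2s}\Delta_\eta v+\big(\Phi-\tfrac l4e^{2s}\big)v=e^{bs}\,\frac{|v|^\e-1}\e\,v .
\end{equation}
Here $\Phi=\Phi_{\tau+l/4,\,a/2}$, where
\[
\Phi_{\alpha,\beta}(s)=\alpha e^{2s}+\beta-(\alpha+\beta)e^{2\alpha s/(\alpha+\beta)}\ge0 .
\]
As a function of $\alpha,\beta>0$, $\Phi_{\alpha,\beta}$ is nonnegative, concave and homogeneous of degree one. Hence it is nondecreasing in $\alpha$ and in $\beta$.

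We have $\Phi(0)=0$ and $\Phi'(s)=(b/\e)(e^{2s}-e^{bs})=abs\,e^{b's}$ for some $b'\in(b,2)$ depending on $s$. Since $b/\e\ge4$, it follows that
\begin{equation}\label{Phi}
\Phi(s)\ge c\,ab\min(s^2,1),\qquad
\Phi(s)\ge c\min(|s|,\e^{-1})\quad\text{if }b\le1\le|s|,
\end{equation}
and that $\Phi(y/\sqrt a)\to b_\infty y^2/2$ locally uniformly.

\subsection{An a priori estimate}

Let $\varphi_0,\varphi_1,\varphi_2$ be the norms of $v$, as a function of $\eta$, in $L^2(|\eta|<1)$, $L^2(\R^l)$ and $H^1(\R^l)$. If $l=0$, all three equal $|v|$. Let $N_i(y)=\|\varphi_i\|_{L^2(S)}$.

\begin{lemma}\label{apriori}
Let $v$ correspond either to a quadric vortex or to the radial ground state, and let $P=P(v)$. For large $k$ we have $P\ge c$, $\sup N_0\ge c$, and
\[
T(v)+\|\nabla_\eta v\|^2+\int(1+\Phi+\rho^2)|v|^2\le CP(1+|\log P|).
\]
\end{lemma}

\begin{proof}
The function $v$ is a critical point of $\frac12E-\frac1{\e(2+\e)}P$. Varying its amplitude, dilating $\eta$ and translating $s$, we get the Pohozaev identities
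\begin{equation}\label{poh}
\e E(v)=P,\qquad\|\nabla_\eta v\|^2=\frac{lP}{2(2+\e)},\qquad\|v\|^2=\frac{2P}{2+\e}.
\end{equation}
Hence $T(v)+\frac a2\int|v|^2=\frac{a+1}{2+\e}P$, and $\int|v|^2\le2P$.

If $l\ge1$, sum the Gagliardo--Nirenberg inequality over unit cubes. As $|v|$ is nonincreasing in $|\eta|$, this gives $\int|v|^{2+4/l}d\eta\le C\varphi_0^{4/l}\varphi_2^2$. By interpolation,
\[
\int|v|^{2+\e}d\eta\le(C\varphi_0)^\e\,\varphi_2^{l\e/2}\,\varphi_1^{2-l\e/2},
\]
which also holds for $l=0$. Put $k'=(k-2)/4$. By H\"older's inequality on $S$ and \eqref{sob}, the integral of $e^{bs}|v|^{2+\e}$ over $S\times\R^l$ is at most
\[
(CN_0)^\e\,\big(e^{2s}N_2^2\big)^{l\e/4}\Big(e^{\frac{2\tau s}{\tau+k'}}N_1^2\Big)^{(\tau+k')\e}
\Big(N_1^2+\frac{\int_S|\nabla_S\varphi_1|^2}{k(k-2)}\Big)^{k\e/4}.
\]
The last three exponents add up to $1$. By the inequality of the means, the expression is at most
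\[
(CN_0)^\e\,\e\Big[\frac l4e^{2s}N_2^2+\Big(\tau e^{2s}+\frac a2-\Phi_{\tau,k'}\Big)N_1^2+\frac{\int_S|\nabla_S\varphi_1|^2}{4(k-2)}\Big].
\]
Now integrate in $y$. The last term in the bracket contributes at most $\frac a{2(k-2)}T(v)\le\frac23T(v)$; this gain comes from the symmetry. Also $\Phi\le C\Phi_{\tau,k'}$, by monotonicity and homogeneity. Using \eqref{poh}, we obtain
\[
1\le(C\sup N_0)^\e(1+C\e-c\e D),\qquad D:=P^{-1}\Big(T(v)+\int\Phi|v|^2\Big).
\]
Thus $D\le C\log(C\sup N_0)$, and in particular $\sup N_0\ge c$. On the other hand,
\[
\sup N_0^2\le\Big(\int|v|^2\int|v_y|^2\Big)^{1/2}\le2P\sqrt D .
\]
Hence $0\le D\le C+C\log P$. The lemma follows from this, \eqref{poh} and \eqref{hardy}.
\end{proof}

\subsection{Convergence of the solutions}

Let $\cN=-\Delta+\xi\cdot\nabla$ on $L^2(\R^2,\gamma)$. Define
\begin{equation}\label{mu}
\mu=\inf\Big\{\int\big(2|\nabla F|^2-|F|^2\log|F|\big)d\gamma:\ F=f(\rho)e^{i\theta},\ f\ge0,\ \int f^2d\gamma=1\Big\}.
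\end{equation}
Gross's inequality \cite{Gro} states that $\int|F|^2\log|F|\,d\gamma\le\int|\nabla F|^2d\gamma$ for normalized $F$. So $\mu\ge0$. Taking $f=\rho/\sqrt2$ gives
\begin{equation}\label{mubound}
\mu\le2-\tfrac12(1-\gamma_E)<1.7887,
\end{equation}
where $\gamma_E$ is Euler's constant.

For $\psi=|\psi|(y,\eta,\rho)e^{i\theta}$, set
\[
I(\psi)=\int\Big(\tfrac12|\psi_y|^2+|\nabla_\eta\psi|^2+2|\nabla_\xi\psi|^2+\tfrac{b_\infty}2y^2|\psi|^2-|\psi|^2\log|\psi|\Big)dy\,d\eta\,d\gamma .
\]
Write $|\psi|_2$ for the norm in $L^2(dy\,d\eta\,d\gamma)$. Let $\mu_*$ be the infimum of $I$ over smooth compactly supported $\psi$ of this form with $|\psi|_2=1$. Define $\lambda\ge1$ by $\lambda^2-\lambda=b_\infty$, and let $g$ be the $L^2$-normalized multiple of $\exp(-\lambda y^2/2-|\eta|^2/4)$.

\begin{lemma}\label{prod}
If $|\psi|_2=1$ and all terms in $I(\psi)$ are integrable, then $I(\psi)\ge\mu_*$. Equality implies $\psi=g(y-y_0,\eta-\eta_0)F(\xi)$, where $F$ is a minimizer for \eqref{mu}, and $y_0=0$ if $b_\infty>0$.
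\end{lemma}

\begin{proof}
Write $\psi=\Psi(y,\eta)F_{y,\eta}(\xi)$ with $\Psi\ge0$ and $F_{y,\eta}$ normalized in $L^2(\gamma)$. Then
\[
I(\psi)\ge\mu+\int\Big(\frac{\Psi_y^2}{2\lambda}+|\nabla_\eta\Psi|^2-\Psi^2\log\Psi\Big)+\frac{\lambda-1}{2\lambda}\int\big(\Psi_y^2+\lambda^2y^2\Psi^2\big).
\]
When $\Psi$ is positive and continuous, equality holds only if $F_{y,\eta}$ is a minimizer independent of $(y,\eta)$. By the Euclidean logarithmic Sobolev inequality and its equality cases \cite{C}, the first integral is minimized exactly by the translates of $g$. The second is minimized by $g$, and not by a nontrivial translate in $y$. Truncated products $gF$ show that the resulting lower bound is $\mu_*$.
\end{proof}

Let $B_R$ be the ball of radius $R$ in the variables $(y,\eta,\xi)$.

\begin{proposition}\label{conv}
We can shift the origin of $y$ to a point with $s=s_k\to0$ so that the rescaled quadric vortices converge in $C^1_{\rm loc}$ to a positive multiple of $g(y,\eta)F(\xi)$, where $F$ is a minimizer for \eqref{mu}. Moreover,
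\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{k\to\infty}\int_{B_R^c}e^{bs}|v|^{2+\e}=0 .
\end{equation}
\end{proposition}

\begin{proof}
{\it Upper bound.} By minimality and \eqref{poh}, $P^{\e/(2+\e)}\le\e E(\psi)/P(\psi)^{2/(2+\e)}$ for every test function $\psi$ as above. With $Z=\int e^{bs}|\psi|^2\to1$, we have
\begin{align*}
\e E(\psi)&=Z+\e\Big(T(\psi)+\|\nabla_\eta\psi\|^2+\int(\Phi-\tfrac l4e^{2s})|\psi|^2\Big),\\
P(\psi)&=Z+\e\int e^{bs}\frac{|\psi|^\e-1}\e|\psi|^2 .
\end{align*}
Taking logarithms and dividing by $\e$, we find
\begin{equation}\label{upper}
\limsup\tfrac12\log P\le\mu_*-l/4 .
\end{equation}
So the bound in Lemma \ref{apriori} is uniform.

{\it Choice of center.} Since $\sup N_0\ge c$ and $N_0'$ is bounded in $L^2$, we have $N_0\ge c/2$ on an interval of fixed length. This interval contains a point $y_k=\sqrt a\,s_k$ with $\Phi(s_k)\le C$. By the bound on $\int\rho^2|v|^2$, a fixed amount of $\int|v|^2$ lies within a fixed distance of $(y_k,0,0)$.

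If $b_\infty>0$, then $y_k$ is bounded by \eqref{Phi}. We replace it by $0$ and set $s_\infty=\Phi_\infty=0$.

If $b_\infty=0$, then $s_k$ is bounded by \eqref{Phi}. Assume $s_k\to s_\infty$ and $\Phi(s_k)\to\Phi_\infty$, and move the origin of $y$ to $y_k$. For bounded $s$ we have $\pd_y^2\Phi=O(b)\to0$. Since $\Phi\ge0$, this forces $\Phi\to\Phi_\infty$ locally uniformly in $y$. The formula $\Phi=(\tau+l/4)\big(e^{2s}-1-2(e^{bs}-1)/b\big)$ shows that
\begin{equation}\label{Phiinf}
\Phi_\infty\ge(2+l/4)\,\zeta,\qquad\zeta:=e^{2s_\infty}-1-2s_\infty\ge0 .
\end{equation}
In both cases \eqref{Phiinf} holds, and $e^{bs}\to1$ locally.

{\it The limit.} The functions $v$ are bounded in $H^1_{\rm loc}(\R^{3+l})$. The coefficients of \eqref{veq} converge locally, and for any fixed $\delta>0$ its right side is $O(1+|v|^{1+\delta})$ when $k$ is large. By elliptic regularity, $v\to v_\infty\ne0$ in $C^1_{\rm loc}$. By Fatou's lemma, $v_\infty$ and its gradient are in $L^2$, and $|v_\infty|_2^2\le\liminf P$. The function $\psi=v_\infty(y,e^{s_\infty}\eta,\xi)$ solves
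\begin{equation}\label{limeq}
-\tfrac12\psi_{yy}-\Delta_\eta\psi+2\cN\psi+\big(\tfrac{b_\infty}2y^2+\Phi_\infty-\tfrac l4e^{2s_\infty}\big)\psi=\psi\log|\psi| .
\end{equation}
The positive part of $|\psi|^2\log|\psi|$ is integrable, by Gross's inequality in $\xi$ and Sobolev's in $(y,\eta)$. Test \eqref{limeq} with cutoffs of $\psi$. We find that all terms of $I(\psi)$ are integrable, and that
\[
\log|\psi|_2=I(\psi/|\psi|_2)+\Phi_\infty-\tfrac l4e^{2s_\infty}.
\]
Since $|v_\infty|_2=e^{ls_\infty/2}|\psi|_2$, Lemma \ref{prod} gives
\[
\log|v_\infty|_2\ge\mu_*-l/4+(\Phi_\infty-l\zeta/4).
\]
Compare this with \eqref{upper} and \eqref{Phiinf}. We conclude that $s_\infty=\Phi_\infty=0$, that $P\to|v_\infty|_2^2$, and that $v_\infty/|v_\infty|_2$ minimizes $I$. The convergence of $P$ gives \eqref{tight}. Finally we apply Lemma \ref{prod}. Symmetry gives $\eta_0=0$, and we absorb $y_0$ into the shift.
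\end{proof}

\subsection{Positivity away from the center}

\begin{lemma}\label{far}
There is $R_0$ such that, for large $k$ and every $w$ of finite energy which vanishes on $B_{R_0}$,
\[
E(w)-(1+\e^{-1})\int e^{bs}|v|^\e|w|^2\ge1.9\,\|w\|^2 .
\]
No symmetry of $w$ is assumed.
\end{lemma}

\begin{proof}
The radial ground state minimizes $\|u\|_{H^1}/\|u\|_{L^{p+1}}$ on all of $H^1(\R^n)$. By \eqref{poh} and the lower bound on its value of $P$ in Lemma \ref{apriori},
\[
\e E(w)\ge e^{-C\e}P(w)^{2/(2+\e)}\qquad\text{for all }w .
\]
By a dilation of $\R^n$, we may replace $E(w)$ by $E(w)-1.9\|w\|^2$ at the cost of a factor $(1-1.9/\tau)^{2\tau\e/(2+\e)}$ on the right. Since $\tau\ge2$, this only changes $C$. For $w$ vanishing on $B_R$, H\"older's inequality gives
\[
(1+\e)\int e^{bs}|v|^\e|w|^2\le e^{\e}\Big(\int_{B_R^c}e^{bs}|v|^{2+\e}\Big)^{\e/(2+\e)}P(w)^{2/(2+\e)} .
\]
It suffices that the integral over $B_R^c$ be at most $e^{-3(C+1)}$. This holds for large $R$ by \eqref{tight}.
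\end{proof}

\section{The limiting vortex}\label{s4}

In this section $F=f(\rho)e^{i\theta}$ is any minimizer for \eqref{mu}, and norms and inner products are those of $L^2(\gamma)$. Thus $\|f\|=1$ and
\begin{equation}\label{Feq}
2\cN F=(\log f+\mu)F .
\end{equation}
For $m\in\mathbb Z$ define
\[
H_m=2\Big(-\pd_\rho^2-\frac1\rho\pd_\rho+\rho\pd_\rho+\frac{m^2}{\rho^2}\Big)-\log f-\mu,\qquad
A_m=\begin{bmatrix}H_{m+1}-\frac12&-\frac12\\[2pt]-\frac12&H_{m-1}-\frac12\end{bmatrix}.
\]
The $A_m$ are the angular blocks of the Hessian at $F$. We will use the functions
\[
f_\pm=f'\pm f/\rho,\qquad f_1=\rho f .
\]

\subsection{The profile}

\begin{lemma}\label{kappa}
For $\rho>0$ we have $f>0$ and $0\le f_-\le f/\sqrt{24}$.
\end{lemma}

\begin{proof}
By elliptic regularity $F\in C^1$. At a zero $\rho>0$ of $f$ we would have $f'=0$, and Osgood's uniqueness theorem would give $f\equiv0$. So $f>0$. Let $f_0=f/\rho$ and $\kappa=f_0'/f_0=f_-/f$. Equation \eqref{Feq} reads
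\begin{equation}\label{f0}
2(\rho^3e^{-\rho^2/2}f_0')'=\rho^2e^{-\rho^2/2}f\,(2-\mu-\log f).
\end{equation}
Near $\rho=0$ the right side is positive. So $f_0$ increases there, and integration gives $0<\kappa\le C\rho|\log f|$. By Gronwall's inequality $\log f_0$ is bounded near $0$. Hence $\kappa(0+)=0$.

Write \eqref{f0} as $2\big(\kappa'+\kappa^2+(3/\rho-\rho)\kappa\big)=2-\mu-\log f$ and differentiate. With $W=\rho e^{-\rho^2/2}f^2$, the result is
\[
2(W\kappa')'=W\Big(1+\frac6{\rho^2}\Big)\Big(\kappa-\frac\rho{6+\rho^2}\Big).
\]
Note that $0\le\rho/(6+\rho^2)\le1/\sqrt{24}$. Suppose $\kappa$ leaves $[0,1/\sqrt{24}]$. Then at some $\rho_1$ it is outside this interval and moving away from it. From there on $|W\kappa'|$ increases, so $|\kappa|$ is at least a positive multiple of $Y(\rho)=\int_{\rho_1}^\rho W^{-1}$. But $\int W\kappa^2d\rho=\|f_-\|^2$ is finite. Thus $WY^2$ and its reciprocal $Y'/Y^2$ are both integrable at infinity, which is impossible.
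\end{proof}

It follows that $|\log f|\le C(1+|\log\rho|+\rho)$. So $H_m$ is self-adjoint and bounded below, with compact resolvent and form domain $\{u:ue^{im\theta}\in H^1(\gamma)\}$. The space $C_c^\infty(0,\infty)$ is a form core, even for $m=0$, since a point in the plane has zero capacity.

The functions $f_\pm,f_1$ and their derivatives grow at most exponentially. Apply $\pd_1\pm i\pd_2$ to \eqref{Feq}, and also multiply \eqref{Feq} by $\xi_1\pm i\xi_2$. This gives
\begin{equation}\label{ids}
\begin{aligned}
H_2f_-&=-\tfrac32f_-+\tfrac12f_+,&\qquad H_2f_1&=2f_1-4f_-,\\
H_0f_+&=-\tfrac32f_++\tfrac12f_-,& H_0f_1&=2f_1-4f_+ .
\end{aligned}
\end{equation}

\subsection{Estimates of eigenvalues}

Let $E_0(H_m)\le E_1(H_m)\le\cdots$ be the eigenvalues of $H_m=H_{-m}$.

\begin{lemma}\label{evs}
We have $E_0(H_0)\ge-\frac32$, $E_0(H_1)=0$, $E_0(H_2)\ge\frac{13}8$, and
\[
E_i(H_m)\ge1.8(|m|+2i)-2.5 .
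\]
\end{lemma}

\begin{proof}
If $\varphi>0$ and $H_m\varphi\ge E\varphi$ on $(0,\infty)$, then $H_m\ge E$. For $m=0$ take $\varphi=f_+$, and for $m=1$ take $\varphi=f$. For $m=2$ take $\varphi=\rho^{0.9}f$. Since $\kappa^2\le1/24$,
\[
\frac{H_2\varphi}\varphi=2\Big(\frac{0.39}{\rho^2}-\frac{1.8\kappa}\rho+0.9\Big)\ge2\Big(0.9-\frac{0.81}{24\cdot0.39}\Big)>\frac{13}8 .
\]

Since $f/\rho$ is nondecreasing and $\int\rho^2d\gamma=2$, its value at $0$ is at most $1/\sqrt2$. So Lemma \ref{kappa} gives $\log f\le\log(\rho/\sqrt2)+\rho/\sqrt{24}$. Now use the tangent line bounds
\[
\log\frac\rho{\sqrt2}\le0.06\rho^2+\frac12\Big(\log\frac{25}6-1\Big),\qquad\frac\rho{\sqrt{24}}\le0.035\rho^2+\frac{25}{84}.
\]
The two constants add up to less than $0.5112$. By \eqref{mubound}, $\log f+\mu\le0.095\rho^2+2.3$. The operator $2\cN-0.095\rho^2$ is unitarily equivalent to the oscillator $2(-\Delta+0.45^2\rho^2-1)$ on $L^2(\R^2)$. Its eigenvalues with angular momentum $m$ are $1.8(|m|+2i)-0.2$. The last claim follows from the minimax principle.
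\end{proof}

\begin{lemma}\label{pos}
Let $B_m(J,\omega)=A_m+J-\omega\sigma_3$, with $J\ge0$.

(a) $B_m(J,1.4)>0$ if $m\ge2$, or if $m=1$ and $J\ge1$, or if $m=0$ and $J\ge2$. The form of $B_0(1,1.4)$ is positive on a subspace of codimension one.

(b) $B_1(J,1.8)>0$ if $J\ge1$.

(c) $B_m(J,\frac12)>0$ if $m\in\{0,1\}$ and $J\ge2$, or if $m=-1$ and $J\ge3$. The form of $B_{-1}(2,\frac12)$ is positive on a subspace of codimension one.
\end{lemma}

\begin{proof}
The off-diagonal entries are $-\frac12$. It is therefore enough that the diagonal entries have positive lower bounds with product greater than $\frac14$. Lemma \ref{evs} gives the following bounds. A star means that the first component is taken orthogonal to the ground state of $H_{m+1}$.
\[
\begin{array}{c|cccc|c|cccc}
\omega&1.4&1.4&1.4&1.4&1.8&0.5&0.5&0.5&0.5\\
m&\ge2&1&0&0^*&1&0&1&-1&-1^*\\
J&0&1&2&1&1&2&2&3&2\\ \hline
\text{first entry}&1&0.725&0.1&2&0.325&1&2.625&0.5&2.1\\
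\text{second entry}&0.9&0.4&2.9&1.9&0.8&2&0.5&4.625&3.625
\end{array}
\]
Each product exceeds $\frac14$.
\end{proof}

\subsection{The block $A_1$}

The case $m=1$, $J=0$ is missing from Lemma \ref{pos}. Here we locate the frequencies directly.

\begin{proposition}\label{A1}
Suppose $A_1X=\omega\sigma_3X$ with $X\ne0$ and $\omega\in\C$. Then $(X,(A_1-\omega_0\sigma_3)X)>0$, where $\omega_0=1.4$ if $\omega=\sqrt2$, and $\omega_0=1.8$ otherwise.
\end{proposition}

\begin{proof}
{\it Step 1: inner products.} Put $\alpha=\|f_-\|^2\le\frac1{24}$, $\beta=(f_-,f_1)$ and $M=\|f_1\|^2$. Clearly $(f_+,f_1)=\beta+2$. Integration by parts gives $(f_++f_-,f_1)=M-2$ and $\|f_+\|^2-\|f_-\|^2=2$. The symmetry of $H_2$ and \eqref{ids} give $1-\beta=2\beta-4\alpha$. Thus
\[
\beta=\frac{1+4\alpha}3\in\Big[\frac13,\frac7{18}\Big],\qquad M=4+2\beta,\qquad\|f_+\|^2=2+\alpha .
\]
The Rayleigh quotient of $H_2$ at $f_1$ is $R=2-4\beta/M\in[1.67,\frac{12}7]$. That of $H_0$ at $f_+$ is at most $-\frac32+\|f_-\|/(2\|f_+\|)<-\frac32+0.08$. The Rayleigh quotients of two orthogonal vectors add up to at least $E_0+E_1$. Hence, by Lemma \ref{evs},
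\begin{equation}\label{comp}
H_2\ge4.6\ \text{ on }f_1^\perp,\qquad H_0\ge1\ \text{ on }f_+^\perp .
\end{equation}

Let $\Pi$ and $\Pi_+$ be the orthogonal projections onto $f_1^\perp$ and $f_+^\perp$, and let $\delta=\|\Pi f_-\|$. Then
\begin{gather*}
\delta^2=\alpha-\frac{\beta^2}M\le\frac1{24}-\frac1{42}<0.134^2,\qquad\|\Pi f_+\|^2=\frac56+\frac\alpha3<0.848,\\
\|\Pi_+f_1\|^2=M-\frac{M^2}{4(2+\alpha)}\le2+\alpha<1.43^2 .
\end{gather*}
From $f_+=(2H_2+3)f_-$, $f_-=\Pi f_-+(\beta/M)f_1$ and \eqref{comp}, we get
\[
(f_+,\Pi f_-)\ge(12.2-8\beta/M)\delta^2\ge11\delta^2 .
\]
Set $t_0=(M-\beta)/(2+\alpha)\in[2,\frac{13}6]$. It follows that
\begin{equation}\label{cross}
\|\Pi(8f_--t_0f_+)\|^2\le0.848\,t_0^2+(64-176t_0)\delta^2<4 .
\end{equation}

{\it Step 2: two explicit modes.} By \eqref{ids}, for $\omega=\pm\sqrt2$ the vector
\[
K_\omega=\begin{bmatrix}f_--f_1/2\\ f_+-f_1/2\end{bmatrix}-\frac\omega4\begin{bmatrix}f_1\\-f_1\end{bmatrix}
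\]
satisfies $A_1K_\omega=\omega\sigma_3K_\omega$, and Step 1 gives $(K_\omega,\sigma_3K_\omega)=\omega$. These are the familiar center of mass oscillations in a harmonic trap. Let $\mathcal K$ be the space of vectors which are $\sigma_3$-orthogonal to both. Explicitly, $(u,w)\in\mathcal K$ if and only if
\begin{equation}\label{constr}
(f_1,u+w)=0,\qquad(f_+,w)=(f_--f_1,u).
\end{equation}
In Steps 3 and 4 it suffices to consider real $(u,w)\in\mathcal K$. Write
\[
u=sf_1+\tilde u,\quad w=tf_++\tilde w,\quad\tilde u\perp f_1,\quad\tilde w\perp f_+,\quad U=\|\tilde u\|,\quad W=\|\tilde w\| .
\]
By \eqref{constr}, $t=-t_0s+(f_-,\tilde u)/(2+\alpha)$, and the last term is at most $0.067U$ in absolute value. With \eqref{cross} this gives
\begin{equation}\label{two}
\|\Pi(8sf_-+tf_+)\|\le2|s|+0.062U,\qquad|t|\,\|f_-\|\le0.443|s|+0.014U .
\end{equation}

{\it Step 3: $A_1-2\sigma_3$ is positive on $\mathcal K$.} Its form is
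\[
(u,(H_2-\tfrac52)u)+(w,(H_0+\tfrac32)w)-(u,w).
\]
By \eqref{ids} and $(f_1,w)=-sM$, this equals
\begin{align*}
&(2-3\beta)s^2+(\tilde u,(H_2-\tfrac52)\tilde u)+(\tilde w,(H_0+\tfrac32)\tilde w)\\
&\qquad-(\tilde u,8sf_-+tf_++\tilde w)+t(f_-,\tilde w)+\tfrac12t^2(f_-,f_+).
\end{align*}
The last term is nonnegative. By \eqref{comp} and \eqref{two}, the form is at least
\[
\tfrac56s^2+2.038U^2+2.5W^2-2|s|U-1.014UW-0.443|s|W .
\]
The three products are at most $0.6s^2+1.67U^2$, $0.3U^2+0.86W^2$ and $0.1s^2+0.5W^2$, respectively. So the form is positive unless $s=U=W=0$, in which case $u=w=0$.

{\it Step 4: an eigenvalue $\omega\in[\sqrt2,2]$ on $\mathcal K$ lies in $(1.59,1.79)$.} The equations are
\[
(H_2-\tfrac12-\omega)u=\tfrac12w,\qquad(H_0-\tfrac12+\omega)w=\tfrac12u .
\]
Test the first with $\tilde u$ and the second with $\tilde w$. By \eqref{ids}, \eqref{comp} and \eqref{two},
\[
4.2U\le2|s|+0.062U+W,\qquad3.8W\le(1.43+0.443)|s|+1.014U .
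\]
Hence $U\le0.645|s|$, and $s\ne0$. Now test the first equation with $f_1$, using \eqref{constr}. This gives $\omega=R-4(f_-,\tilde u)/(sM)$. Therefore
\[
|\omega-R|\le4\cdot0.134\cdot0.645\cdot\tfrac3{14}<0.075,
\]
which proves the claim.

{\it Step 5: conclusion.} If $X'\in\mathcal K$ is an eigenvector, then $(\omega-2)(X',\sigma_3X')>0$ by Step 3, so $\omega$ is real. By Step 4, $\omega\ne\sqrt2$ and $\omega\notin[1.79,2]$. Hence $(\omega-1.8)(X',\sigma_3X')>0$.

Now let $X$ be any eigenvector. The quantity to be estimated is $(\omega-\omega_0)(X,\sigma_3X)$. If $\omega\ne\pm\sqrt2$, then $X\in\mathcal K$ and we are done. Otherwise $X=cK_\omega+X'$, where $X'\in\mathcal K$ is zero or an eigenvector for $\omega$. If $\omega=\sqrt2$, then $X'=0$ and both factors are positive. If $\omega=-\sqrt2$, both factors are negative.
\end{proof}

\section{The spectrum of $\cL$}\label{s5}

\subsection{Compactness of neutral vectors}

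We return to the sequence of Section \ref{s3}, centered as in Proposition \ref{conv}. Up to positive factors, the forms of $\cA$ and $\sigma_3$ become
\begin{align*}
\fa_k(X)&=E(h_1)+E(h_2)-\int e^{bs}|v|^\e\Big(\e^{-1}|X|^2+\tfrac12|e^{-i\theta}h_1+e^{i\theta}h_2|^2\Big),\\
\fs_k(X)&=\|h_1\|^2-\|h_2\|^2 .
\end{align*}
Equation \eqref{eig} becomes $\fa_k(\cdot,X)=\omega\,\fs_k(\cdot,X)$ with $\omega=\tau\Omega$.

Fix the labels $(j_1,j_2,q)$ of a sector. We identify $X$ with its finitely many coefficients in \eqref{sector}, which are functions of $(y,\eta,\xi)$. By \eqref{grad} and \eqref{cas}, on a fixed ball the form $\frac1{2a}\int|\nabla_SX|^2$ tends to $\int2|\nabla_\xi X|^2+j|X|^2$. The scalar potential in $\fa_k$ is
\[
\Phi-\tfrac l4e^{2s}-e^{bs}\,\frac{|v|^\e-1}\e .
\]
It is locally bounded below, uniformly in $k$, and converges locally uniformly on $\{\rho>0\}$ to $\frac{b_\infty}2y^2-\frac l4-\log|v_\infty|$. Likewise $e^{bs}|v|^\e$ is locally bounded and tends to $1$ on $\{\rho>0\}$. In view of \eqref{limeq} and \eqref{Feq}, the limiting forms $\fs$ and $\fa$ are those of $\sigma_3$ and of
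\begin{equation}\label{limop}
\bigoplus_{c+2m=q}(A_m+j+\mathcal O),\qquad
\mathcal O=-\tfrac12\pd_y^2+\tfrac{\lambda^2}2y^2-\tfrac\lambda2-\Delta_\eta+\tfrac14|\eta|^2-\tfrac l2 .
\end{equation}
The oscillator $\mathcal O$ has the simple eigenvalue $0$, with eigenfunction $g$. Its other eigenvalues are at least $1$. Thus each summand in \eqref{limop} is a direct sum of blocks $A_m+J$, where $J=j$ occurs once and all other values satisfy $J\ge j+1$.

\begin{lemma}\label{cpt}
Suppose that each $X_k$ lies in a sector, $\|X_k\|=1$, and $\fa_k(X_k)=\fs_k(X_k)=0$. Then along a subsequence the labels of the sector are constant, $j\le2$, and $X_k$ converges weakly in $H^1_{\rm loc}$ to some $X\ne0$ in the domain of $\fa$. Moreover,
\begin{equation}\label{nonpos}
\fa(X)-\omega_0\fs(X)\le0\qquad\text{for all }|\omega_0|\le1.8 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $j\le2$. Choose functions $\chi,\tilde\chi$ of $(y,\eta,\rho)$ with $\chi^2+\tilde\chi^2=1$, $\chi=1$ on $B_R$, $\chi=0$ outside $B_{2R}$, and gradients $O(1/R)$. The localization error in $\fa_k$ is $O(R^{-2})$. Apply Lemma \ref{far} to both components of $\tilde\chi X_k$. For $R\ge R_0$ and large $k$ we get
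\begin{equation}\label{ims}
(\fa_k-\omega_0\fs_k)(\chi X_k)+0.1\big(1-\|\chi X_k\|^2\big)\le CR^{-2}.
\end{equation}
The potential terms are bounded below on $B_{2R}$. So \eqref{ims} bounds $\chi X_k$ in $H^1$, and for large $R$ it also bounds $\|\chi X_k\|$ from below. By the term $|\pd_\theta w|^2/\sin^2t$ in \eqref{grad}, the charges $q$ are then bounded. We may assume that the labels are constant, and that $X_k\to X$ weakly in $H^1_{\rm loc}$, strongly in $L^2_{\rm loc}$, and almost everywhere. Note that $|X|_2\le1$.

By Fatou's lemma, \eqref{ims} holds for $X$ and the limiting forms. For large $R$ this excludes $X=0$. Since $\fa$ is closed and bounded below, letting $R\to\infty$ gives \eqref{nonpos}.

If $j\ge3$ along a subsequence, let $\varphi_k(y,\eta,\rho)$ be the root mean square of $|X_k|$ over the $G$-orbit. By \eqref{grad} and \eqref{cas},
\[
0\ge E(\varphi_k)+\int\Big(\frac{3(k-4)}{a(1+\sin2t)}-(1+\e^{-1})e^{bs}|v|^\e\Big)\varphi_k^2 .
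\]
The same argument, applied to this scalar form, yields $\varphi\ne0$ on which the form of $H_0+2+\mathcal O$ is nonpositive. This is impossible, because $H_0\ge-\frac32$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

(a) If the statement fails, there is a sequence of spectrally unstable quadric vortices as in Section \ref{s3}. Let $X_k$ be the normalized eigenvectors given by Lemma \ref{red}, with rescaled eigenvalues $\omega_k$. Let $X\ne0$ be the limit given by Lemma \ref{cpt}. Its sector has $j\le2$, $q\ge0$, $q\equiv j$ modulo $2$, and $(j,q)\ne(0,0)$. Recall that $m=(q-c)/2$ with $|c|\le j_1-j_2$. There are three cases.

{\it Case 1: $j=0$, $q\ge4$; or $j=1$, $q\ge3$; or $j=2$, $q\ge2$; or $\pi=(1,1)$, $q=0$.} Every block of \eqref{limop} has $m\ge2-j$ and $J\ge j$. By Lemma \ref{pos}(a), $\fa-1.4\fs$ is positive. This contradicts \eqref{nonpos}.

{\it Case 2: $\pi=(1,0)$, $q=1$; or $\pi=(2,0)$, $q=0$.} In the first sector $m\in\{0,1\}$, and we take $\omega_0=1.4$. In the second $m\in\{-1,0,1\}$, and we take $\omega_0=\frac12$. By Lemma \ref{pos}(a) and (c), $\fa-\omega_0\fs$ is positive on a subspace of codimension one.

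On the other hand, by Lemma \ref{red}, $\fa_k$ and $\fs_k$ vanish on a two-dimensional space. Pass to a subsequence along which an orthonormal basis of this space converges locally. Lemma \ref{cpt} applies to each fixed unit linear combination of the basis vectors. So their limits span a two-dimensional space on which $\fa-\omega_0\fs\le0$, a contradiction.

{\it Case 3: $j=0$, $q=2$.} Here $m=1$. Let $Y$ be a smooth element of the sector, with compact support in $\{\rho>0\}$. Both forms in the equation $\fa_k(Y,X_k)=\omega_k\fs_k(Y,X_k)$ converge. Choosing $Y$ with $\fs(Y,X)\ne0$, we see that $\omega_k$ has a limit $\omega\in\C$. Since such $Y$ form a core,
\[
(A_1+\mathcal O)X=\omega\sigma_3X .
\]
Expand $X$ in eigenfunctions of $\mathcal O$, and choose $\omega_0\in\{1.4,1.8\}$ as in Proposition \ref{A1}. Every nonzero component contributes a positive amount to $\fa(X)-\omega_0\fs(X)$. For $J=0$ this is Proposition \ref{A1}, and for $J\ge1$ it is Lemma \ref{pos}(a) and (b). This again contradicts \eqref{nonpos}, and proves (a).

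(b) It suffices to prove the claim along a subsequence of any given sequence. By \eqref{ids}, $(f_-,f_+)$ is an eigenvector of $A_1$ with eigenvalue $-2$. Interchanging its components gives one for $A_{-1}$. Each of the four sectors with $\pi=(1,0)$ and $q=\pm1,\pm3$ contains a block $A_{\pm1}+1$. So in each of them there is a smooth $Y$, compactly supported in $\{\rho>0\}$, with $\fa(Y)<0$. Then $\fa_k(Y)<0$ for large $k$. Since $\pi$ has dimension $k$, the operator $\cA$ has at least $4k$ negative eigenvalues. \qed

\begin{rem}
Some upper bound on $p$ is necessary. For $p>p_c$, the argument for the ground state in \cite[\S2.2]{CGNT} gives a real unstable eigenvalue in the sector $j=q=0$. The remaining window $1+4/(n+6)<p\le p_c$ corresponds to $\frac12\le\tau<2$, and in our units the continuous spectrum begins at $\omega=\pm\tau$. The proof of Proposition \ref{A1} points to a mode of negative energy with frequency near $1.7$. We therefore expect a weak instability once $\tau$ falls below that frequency, but we do not prove it.
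\end{rem}

\subsection{Consequences for the dynamics}\label{sdyn}

A growing mode would amplify a perturbation of size $\delta$ to size one in a time of order $|\log\delta|$. The quadric vortices persist much longer.

\begin{corollary}\label{dyn}
Let $Q$ be as in Theorem \ref{main}. There are $C,N,c>0$, depending on $Q$, such that $\|e^{t\cL}\|_{H^1\to H^1}\le C(1+|t|)^N$. If $\psi$ solves \eqref{nls} and $\|\psi(0)-Q\|_{H^1}\le\delta$ with $\delta$ small, then
\[
\|\psi(t)-e^{it}Q\|_{H^1}\le\delta^{1/2}\qquad\text{for }|t|\le\delta^{-c}.
\]
\end{corollary}

\begin{proof}
We use the exponential trichotomy theorem of Lin and Zeng \cite{LZ}. It applies to a linear Hamiltonian system whose energy form is bounded, and coercive on a subspace of finite codimension. It states that the flow grows at most polynomially on an invariant complement of the generalized eigenspaces for eigenvalues off the imaginary axis. By Theorem \ref{main} there are no such eigenvalues. This gives the bound on $H^1$, and by duality on $H^{-1}$.

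Let $h=e^{-it}\psi-Q$. Since $p<2$, the nonlinear term in the equation for $h$ is $O(|h|^p)$, so its $H^{-1}$ norm is at most $C\|h\|_{H^1}^p$. While $h$ is small, conservation of the action and interpolation give $\|h(t)\|_{H^1}\le C\delta+C\|h(t)\|_{H^{-1}}$. By Duhamel's formula, $D=\sup_{|t|\le T}\|h(t)\|_{H^1}$ therefore satisfies
\[
D\le C(1+T)^N(\delta+TD^p).
\]
A continuity argument gives $D\le2C(1+T)^N\delta\le\delta^{1/2}$ for $T=\delta^{-c}$, if $c$ is small.
\end{proof}

\end{document}
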